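# Asymptotic completeness for the sub-Ohmic spin-boson model holds exactly below the critical coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the scattering theory of a qubit coupled to a massless field with spectral density of order $k^s$ near zero, where $0<s<1$. We prove that the model is asymptotically complete if and only if it has a ground state, and that this happens if and only if the coupling is strictly below the critical coupling of the associated Ising model. At and above the critical coupling, every state emits infinitely many bosons. No parameter is assumed to be small. The main estimate is a soft boson bound, obtained from a closed linear equation for the gradient in the ground state representation.

## 1. Introduction

The subject of this paper is the long time behaviour of the massless spin-boson model with an infrared singular coupling. One expects an excited qubit to pass its energy to freely escaping bosons and settle in the ground state. Asymptotic completeness is the statement that all states behave in this way. We determine exactly when it holds for sub-Ohmic fields, a standard class in the theory of quantum dissipation (see [19]).

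Dam and Møller [4] use the spin-parity symmetry to locate the essential spectrum of spin-boson type models and to study their ground states and excited states. Their existence theorem for massless fields assumes that the form factor $f$ lies in $\mathcal D(\omega^{-1})$. This fails for sub-Ohmic fields. Because of the symmetry, a ground state still exists at weak coupling [14, 1, 15]. Betz, Hinrichs, Kraft and Polzer [3] proved that it disappears at strong coupling; see also [22, 24].

Asymptotic completeness is known for massive or infrared cut off fields [7, 12], and for small perturbations of a solvable model [23]. For the massless spin-boson model it was proved by De Roeck, Griesemer and Kupiainen [5] and by Faupin and Sigal [11]. Both proofs require weak coupling and infrared regularity. They rest on the boson number bound of [6], which is uniform in time only in the infrared regular case. Asymptotic fields for massless and infrared singular models are constructed in [13, 8], but completeness is not proved there. We know of no published proof of completeness for a sub-Ohmic field at any nonzero coupling.

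We first show, for every coupling, that the outgoing field carries all the energy above the bottom of the spectrum. The argument combines causality with analytic continuation, as in the derivation of dispersion relations. It reduces completeness to showing that states of low energy emit only finitely many bosons.

That bound is the main step. We replace the annihilation operators by the gradient in the ground state representation. As in the method of Helffer and Sjöstrand [16], the gradient satisfies a closed linear equation. Its coefficients are covariances of an Ising model in an external field of arbitrary sign, and the inequality of Ding, Song and Sun [9] bounds them throughout the subcritical phase. A Poincaré inequality controls the hard part of the gradient by the soft part. The soft part is then estimated by Kato's method of smooth perturbations [17]. The small parameter is the frequency separating soft from hard bosons, which we may choose freely.

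## 2. Notation and definitions

Let $\mathcal H=L^2((0,\infty))$ and let $\omega$ be multiplication by the variable $k$. Inner products are antilinear in the first entry. The bosonic Fock space $\mathcal F_b(\mathcal H)$, the vacuum $\Omega$, and the operators $a(h)$, $a^\dagger(h)$, $\varphi(h)=a(h)+a^\dagger(h)$, $\Gamma$, $d\Gamma$ and $N=d\Gamma(1)$ are as in [4]. We write $V(h)=e^{i\varphi(h)}$, and $a(k)$ for the pointwise annihilation operator. Recall that

$$\|\varphi(h)\psi\|\le 2\|(1+\omega^{-1/2})h\|\,\|(d\Gamma(\omega)+1)^{1/2}\psi\|,\qquad \pm\varphi(h)\le d\Gamma(\omega)+\|\omega^{-1/2}h\|^2. \tag{2.1}$$

A computation on exponential vectors shows that

$$h_n\to0\text{ weakly}\quad\Longrightarrow\quad e^{\|h_n\|^2/2}V(h_n)\to1\text{ weakly}. \tag{2.2}$$

For $\varepsilon>0$ we put $\mathcal H_\varepsilon=L^2((\varepsilon,\infty))$, $g^<=1_{(0,\varepsilon)}g$ and $g^>=g-g^<$. The Fourier transform is $\widehat g(k)=\int e^{ikt}g(t)\,dt$.

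**Lemma 2.1.** *Let $g\in L^\infty(\mathbb R)$ vanish on a half line. If the distribution $\widehat g$ vanishes on an open interval, then $g=0$.*

Indeed, $\widehat g$ is the boundary value of a function holomorphic in a half plane, and Schwarz reflection shows that this function is zero.

## 3. The spin-boson model

On $\mathcal K=\mathbb C^2\otimes\mathcal F_b(\mathcal H)$ we consider

$$H=\eta\,\sigma_z\otimes1+1\otimes d\Gamma(\omega)+\sigma_x\otimes\varphi(v),\qquad v=\alpha f,$$

with $\eta\in\mathbb R\setminus\{0\}$ and $\alpha>0$. The following assumption is in force throughout.

**Hypothesis 1.** The function $f\in\mathcal H$ is continuous and strictly positive on $(0,\infty)$, and $C^1$ on $(0,1]$. There are $s\in(0,1)$ and $c,C>0$ such that

$$ck^s\le f(k)^2\le Ck^s,\qquad |(f^2)'(k)|\le Ck^{s-1}\qquad(0<k\le1).$$

**Example 3.1.** The standard choice $f(k)^2=k^se^{-k/k_c}$ satisfies Hypothesis 1. A model over $L^2(\mathbb R^\nu)$ with dispersion $|k|$ is equivalent to one of the above form together with a decoupled free field. In that case $f(k)^2$ is the integral of the squared modulus of the form factor over the sphere of radius $k$.

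By (2.1), $H$ is selfadjoint on $\mathcal D(d\Gamma(\omega))$ and bounded below. Let $E$ be the bottom of its spectrum. Put

$$\mathfrak D=\{h\in\mathcal H\mid \overline hv\in C_c^\infty((0,\infty))\},\qquad V_\pm(h)=\lim_{t\to\pm\infty}e^{itH}V(e^{-it\omega}h)e^{-itH}\quad(h\in\mathfrak D).$$

We recall in Section 4 that these limits exist, and we define the energy $H^\pm$ and the number $N^\pm$ of the asymptotic bosons. The latter may take the value $\infty$. We call $H$ **asymptotically complete** if, for each sign, the vectors $V_\pm(h)\psi$ with $h\in\mathfrak D$ and $\psi$ an eigenvector of $H$ span a dense subspace of $\mathcal K$.

Let $X$ be the stationary Markov process on $\{\pm1\}$ with jump rate $|\eta|$, and set

$$W(\tau)=\int_0^\infty v(k)^2e^{-k|\tau|}\,dk .$$

Let $\langle\cdot\rangle_T$ be the expectation obtained by weighting the law of $X$ with $\exp\big(\frac12\iint_{[-T,T]^2}W(\tau-\tau')X_\tau X_{\tau'}\big)$ and normalising. The two point function and the susceptibility of this Ising model are

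$$G(\tau)=\lim_{T\to\infty}\langle X_0X_\tau\rangle_T,\qquad \chi=\int_{\mathbb R}G(\tau)\,d\tau .$$

We define $\alpha_c=\sup\{\alpha\mid\chi<\infty\}$. Our main result is the following.

**Theorem 3.2.** *We have $0<\alpha_c<\infty$, and the following are equivalent:*

1. *$\alpha<\alpha_c$.*
2. *$\chi<\infty$.*
3. *$H$ has a ground state.*
4. *$H$ is asymptotically complete.*

A weaker form of completeness survives the phase transition.

**Theorem 3.3.** *For every $\alpha>0$ we have $H=E+H^\pm$. In particular, $H$ is purely absolutely continuous on $\ker(H-E)^\perp$.*

Recall from [4] that the spin-parity symmetry splits $H$ into the fiber operators $F_{\pm|\eta|}=\pm|\eta|\Gamma(-1)+d\Gamma(\omega)+\varphi(v)$.

**Corollary 3.4.** *Let $\psi\in\mathcal K$ be normalised and put $\psi_t=e^{-itH}\psi$.*

1. *Let $\alpha<\alpha_c$ and let $\Psi$ be the normalised ground state. Then $\mathcal W_\pm V(h)\Omega=V_\pm(h)\Psi$ defines unitary maps $\mathcal W_\pm:\mathcal F_b(\mathcal H)\to\mathcal K$ with $\mathcal W_\pm^*H\mathcal W_\pm=E+d\Gamma(\omega)$. They identify $F_{-|\eta|}$ and $F_{|\eta|}$ with the parts of $E+d\Gamma(\omega)$ with an even and an odd number of bosons, respectively. Moreover,*
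$$\lim_{n\to\infty}\limsup_{|t|\to\infty}\|1(N>n)\psi_t\|=0,\qquad \lim_{|t|\to\infty}\langle\psi_t,B\psi_t\rangle=\langle\Psi,B\Psi\rangle$$
*for all $B=M\otimes V(g)$ with $M$ a matrix and $g\in\mathcal H$.*
2. *Let $\alpha\ge\alpha_c$. Then $N^\pm=\infty$ on all of $\mathcal K$, and $\lim_{|t|\to\infty}1(N\le n)\psi_t=0$ for every $n$.*

We do not identify the non-Fock representations that occur for $\alpha\ge\alpha_c$. Sharp ultraviolet cutoffs and the higher order interactions of [4] are not treated.

## 4. Asymptotic fields

Conjugation by $\sigma_x$ changes the sign of $\eta$, so we assume $\eta=-\Delta<0$. Complex conjugation reverses time, so it suffices to prove statements for $t\to+\infty$. The letter $C$ denotes constants that depend only on $\Delta$ and $v$.

We write $\sigma=\sigma_x\otimes1$, $\Lambda=(H-E+1)^{-1/2}$, $B(t)=e^{itH}Be^{-itH}$ and $h_t=e^{-it\omega}h$. The form domain of $H$ is denoted by $\mathcal Q$. For $\xi\in C_c^\infty(\mathbb R)$ let

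$$\sigma[\xi]=\int\widehat\xi(t)\sigma(t)\,dt .$$

By the spectral theorem, $\sigma[\xi]$ maps $\operatorname{Ran}1_J(H)$ into $\operatorname{Ran}1_{J-\operatorname{supp}\xi}(H)$ for closed $J$.

The following construction is standard (see [13, 8]). Let $h\in\mathfrak D$ and $\xi=\overline hv$. Then $\langle h_t,v\rangle=\widehat\xi(t)$, and the derivative of $e^{itH}V(h_t)e^{-itH}$ has norm at most $2|\widehat\xi(t)|$. Hence $V_\pm(h)$ exists as a norm limit. By (2.1), $V_\pm$ extends to a strongly continuous Weyl representation over $\mathcal D(\omega^{-1/2})$, and

$$e^{itH}V_\pm(h)e^{-itH}=V_\pm(e^{it\omega}h).$$

Let $a_\pm(h)$ be the corresponding annihilation operators. From $[H,a(h)]=-a(\omega h)-\langle h,v\rangle\sigma$ we obtain, on $\mathcal Q$,

$$e^{itH}a(h_t)e^{-itH}=a_+(h)+i\int_t^\infty\widehat\xi(u)\sigma(u)\,du,\qquad \sigma[\xi]=i\big(a_+(h)-a_-(h)\big). \tag{4.1}$$

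Let $\mathcal K_\varepsilon$ be the common kernel of the $a_+(h)$ with $h\in\mathcal H_\varepsilon$. These operators lower the energy by at least $\varepsilon$. The orthogonal complement of all vectors $V_+(h)\psi$ with $h\in\mathcal H_\varepsilon$ and $\psi\in\mathcal K_\varepsilon$ reduces $H$ and these Weyl operators. A vector in this complement with energy within $\varepsilon/2$ of its lowest value would lie in $\mathcal K_\varepsilon$. So the complement is zero, and

$$\mathcal K\cong\mathcal K_\varepsilon\otimes\mathcal F_b(\mathcal H_\varepsilon),\qquad V_+(h)\cong1\otimes V(h),\qquad H\cong H|_{\mathcal K_\varepsilon}\otimes1+1\otimes d\Gamma(\omega). \tag{4.2}$$

Let $H^+_\varepsilon\cong1\otimes d\Gamma(\omega)$ and $N^+_\varepsilon\cong1\otimes N$. These operators commute with each other and with $H$, and they increase as $\varepsilon\downarrow0$. Their limits in the joint spectral calculus are $H^+$ and $N^+$.

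We have $0\le H^+\le H-E$, and $H-H^+$ commutes with every $V_+(h)$. The subspace $\operatorname{Ran}1(N^+<\infty)$ is the closure of the union of the subspaces $\operatorname{Ran}1(N^+=N_\varepsilon^+)$. It is therefore generated from $\ker H^+$ by the $V_+(h)$.

The decomposition (4.2) also defines $a_\pm(k)\psi$ for $\psi\in\mathcal Q$, with $\int k\|a_\pm(k)\psi\|^2dk=\langle\psi,H^\pm\psi\rangle$. The Riemann–Lebesgue lemma and (4.1) give

$$a_\pm(h)\psi_t\to0,\qquad\sigma[\xi]\psi_t\to0\qquad\big(h\in\mathfrak D,\ \xi\in C_c^\infty((0,\infty))\big). \tag{4.3}$$

The next lemma compares the field at a late time with the outgoing field.

**Lemma 4.1.** *Let $\psi\in\mathcal Q$ be normalised and $0<\varepsilon\le1/4$.*

1. *$\limsup_{t\to\infty}\langle\psi_t,d\Gamma(\omega1_{(0,\varepsilon)})\psi_t\rangle\le2\langle\psi,H^+\psi\rangle+C\varepsilon^s$.*
2. *If $\psi\in\mathcal K_\varepsilon$, there are finite rank projections $P_n$ on the tensor factor $\mathbb C^2\otimes\mathcal F_b(\mathcal H_\varepsilon)$ of $\mathbb C^2\otimes\mathcal F_b(\mathcal H)$ such that $\lim_n\limsup_{t\to\infty}\|(1-P_n)\psi_t\|=0$.*

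*Proof.* Put $y(u)=\sigma(u)\psi$ and $y_t(u)=1_{\{u>0\}}y(t+u)$. By (4.1), their Fourier transforms satisfy on $(0,\infty)$

$$v(k)\widehat y(k)=i\big(a_+(k)-a_-(k)\big)\psi,\qquad e^{itH}a(k)\psi_t=e^{-ikt}a_+(k)\psi+iv(k)\widehat y_t(k). \tag{4.4}$$

In particular $\int_0^\infty kv^2\|\widehat y\|^2dk<\infty$.

For $\xi\in C_c^\infty((0,\infty))$ define $z$ and $z_t$ by $\widehat z=\xi\widehat y$ and $\widehat z_t=\xi\widehat y_t$. These are the convolutions of $y$ and $y_t$ with $(2\pi)^{-1}\widehat\xi(-\,\cdot)$. Since $\|y(u)\|=1$,

$$\|z_t(u)\|\le1_{\{u>0\}}\|z(t+u)\|+\int_{|u'|\ge|u|}|\widehat\xi(u')|\,du' . \tag{4.5}$$

Here $z\in L^2$, so the first term tends to zero in $L^2(du)$ as $t\to\infty$.

To prove (1), take $\xi_j(k)=\xi(2^jk)$, where $\xi=1$ on $[\frac12,1]$ and $\operatorname{supp}\xi\subset[\frac14,2]$. The last term of (4.5) then has squared $L^2$ norm $C2^j$. Hypothesis 1 gives $\sum_{j\ge1}2^{-j(1+s)}\|\xi_j\widehat y\|^2<\infty$. By dominated convergence in $j$,

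$$\limsup_{t\to\infty}\int_0^\varepsilon kv^2\|\widehat y_t\|^2dk\le C\sum_{2^{-j}\le2\varepsilon}2^{-j(1+s)}2^j\le C\varepsilon^s .$$

Now (1) follows from (4.4).

To prove (2), take $\xi=1$ on $[\varepsilon,L]$. On this interval $a(k)\psi_t=ie^{-itH}v(k)\widehat z_t(k)$. By (4.5), for large $t$ the functions $z_t$ are bounded in $L^2$, and their $L^2$ norms outside $[-R,R]$ are small when $R$ is large. The map $z\mapsto v\widehat z$ is compact from $L^2([-R,R])$ to $L^2([\varepsilon,L])$. Also, $\int_L^\infty\|a(k)\psi_t\|^2dk=O(1/L)$ uniformly in $t$, by conservation of energy. Hence, for finite rank projections $p_n$ increasing to the identity of $\mathcal H_\varepsilon$,

$$\lim_n\limsup_t\langle\psi_t,d\Gamma(1_{(\varepsilon,\infty)}-p_n)\psi_t\rangle=0 .$$

On $\mathcal F_b(\mathcal H_\varepsilon)$ we have $1-\Gamma(p_n)\le d\Gamma(1-p_n)$ and $N\le d\Gamma(\omega)/\varepsilon$. We may therefore take $P_n=1\otimes\Gamma(p_n)1(N\le n)$. ∎

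## 5. Proof of Theorem 3.3

Call a bounded operator $B$ **passive** if

$$\lim_{t\to\infty}1(H\le\lambda')B\psi_t=0\qquad\text{whenever }\lambda'<\lambda\text{ and }\psi\in\operatorname{Ran}1(H\ge\lambda).$$

It is enough to check this for $\psi$ of bounded energy. So the passive operators form a vector space that is closed, among bounded operators, in the norm $|B|=\|B\Lambda\|$.

**Lemma 5.1.** *Every product $\sigma(u_1)\cdots\sigma(u_m)$ is passive.*

*Proof.* The identity is passive. Assume that $B=\sigma(u_1)\cdots\sigma(u_m)$ is passive. We show that $B\sigma(u)$ is passive for every $u$.

Let $\lambda'<\lambda$, and let $\psi\in\operatorname{Ran}1(H\ge\lambda)$ have bounded energy. Take any $t_n\to\infty$ and any bounded sequence $\phi_n\in\operatorname{Ran}1(H\le\lambda')$. Put

$$R(u)=\sum_{j=1}^m1_{\{u>u_j\}}\,\sigma(u_1)\cdots[\sigma(u_j),\sigma(u)]\cdots\sigma(u_m).$$

Since $\frac d{du}\sigma(u)=2\Delta\sigma_y(u)$ is bounded, we can pass to a subsequence along which the limits

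$$g_1(u)=\lim_n\langle\phi_n,B\sigma(u)\psi_{t_n}\rangle,\quad g_2(u)=\lim_n\langle\phi_n,\sigma(u)B\psi_{t_n}\rangle,\quad g(u)=\lim_n\langle\phi_n,R(u)\psi_{t_n}\rangle$$

exist for all $u$. We must show that $g_1=0$. Let $d=\lambda-\lambda'$.

By (4.3), $\widehat g_1$ vanishes on $(0,\infty)$. If $\operatorname{supp}\xi\subset(-\infty,d)$, then the vectors $\sigma[\xi]^*\phi_n$ have energy at most $\lambda''$ for some $\lambda''<\lambda$. As $B$ is passive, $\widehat g_2$ vanishes on $(-\infty,d)$.

Now let $\xi=\overline hv$ be supported in $(0,d)$. The operator $\sigma(u_j)$ commutes with the left side of the first identity in (4.1) at $t=u_j$. Hence

$$[B,a_+(h)]=-i\int\widehat\xi(u)R(u)\,du .$$

We have $a_+(h)\psi_{t_n}\to0$ by (4.3). We also have $\langle a_+^\dagger(h)\phi_n,B\psi_{t_n}\rangle\to0$, because $B$ is passive. Thus $\widehat g$ vanishes on $(0,d)$. Since $g$ vanishes for large negative $u$, Lemma 2.1 gives $g=0$.

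For large positive $u$ we have $g_1-g_2=g=0$, and the Fourier transform of $g_1-g_2$ vanishes on $(0,d)$. A second application of Lemma 2.1 gives $g_1=g_2$. So $\widehat g_1$ vanishes on $(0,\infty)\cup(-\infty,d)=\mathbb R$. As $g_1$ is continuous, it vanishes everywhere. ∎

**Lemma 5.2.** *The operator $M\otimes V(g)$ is passive for every matrix $M$ and every $g\in\mathcal D(\omega^{-1/2})$.*

*Proof.* Let $\mathfrak R$ be the algebra of operators that are bounded on both $\mathcal K$ and $\mathcal Q$. On $\mathfrak R$, multiplication is separately continuous for $|\cdot|$, and $t\mapsto B(t)$ is continuous for $|\cdot|$. Let $\mathfrak A$ be the $|\cdot|$-closure in $\mathfrak R$ of the span of the products in Lemma 5.1. Then $\mathfrak A$ is an algebra of passive operators, and it is invariant under time evolution.

Differentiating $\sigma(t)$ gives $\sigma_y\in\mathfrak A$, so $\mathfrak A$ contains all matrices. Let $H'=H+\Delta\sigma_z$. The Dyson series shows that $e^{itH'}e^{-itH}$ and its inverse belong to $\mathfrak A$. Hence so does

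$$e^{itH'}\sigma_ze^{-itH'}\sigma_z=e^{it(d\Gamma(\omega)+\sigma\varphi(v))}e^{-it(d\Gamma(\omega)-\sigma\varphi(v))}=e^{i\sigma\varphi(g_t)},\qquad g_t=2\int_0^te^{iu\omega}v\,du .$$

Multiplying by matrices, we get $V(\pm g_t)\in\mathfrak A$. So the claim holds on the additive group generated by the $g_t$. By (2.1), it holds on the closure of this group in $\mathcal D(\omega^{-1/2})$.

For real $c$ we have $n(g_{t+c/n}-g_t)\to2ce^{it\omega}v$. The closure therefore contains the real span of the vectors $e^{it\omega}v$, and it remains to see that this span is dense. Suppose

$$\operatorname{Re}\int_0^\infty(1+k^{-1})\,\overline g\,v\,e^{ikt}dk=0\qquad\text{for all }t.$$

Then the Hermitian extension to $\mathbb R$ of the integrable function $(1+k^{-1})\overline gv$ has zero Fourier transform. As $v>0$, this gives $g=0$. ∎

**Proposition 5.3.** *Let $\mathcal L\neq\{0\}$ be a closed subspace that is invariant under all $e^{itH}$ and all $V_+(h)$. Then the bottom $E_*$ of the spectrum of $H|_{\mathcal L}$ equals $E$.*

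*Proof.* Suppose $E_*=E+2d$ with $d>0$. In each decomposition (4.2) we have $\mathcal L\cong(\mathcal L\cap\mathcal K_\varepsilon)\otimes\mathcal F_b(\mathcal H_\varepsilon)$. Hence $H^+\le H-E_*$ on $\mathcal L$.

Fix a small $\varepsilon$ and a normalised $\psi\in\mathcal L$ with energy in $[E_*,E_*+\varepsilon/2]$. Then $\psi\in\mathcal K_\varepsilon$ and $\langle\psi,H^+\psi\rangle\le\varepsilon$.

Let $H_>$ be the spin-boson Hamiltonian on $\mathbb C^2\otimes\mathcal F_b(\mathcal H_\varepsilon)$ with form factor $v^>$. Put $\kappa=\|\omega^{-1/2}v^<\|^2\le C\varepsilon^s$. By (2.1),

$$H_>-\kappa\le H\le H_>+2d\Gamma(\omega1_{(0,\varepsilon)})+\kappa .$$

So there is a unit vector $\Phi$ with $\langle\Phi,H_>\Phi\rangle\le E+2\kappa$. By Lemma 4.1(2), there is a finite orthonormal family $e_j$ in $\mathbb C^2\otimes\mathcal F_b(\mathcal H_\varepsilon)$ such that the operators $B_j=|\Phi\rangle\langle e_j|\otimes1$ satisfy

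$$\liminf_t\sum_j\|B_j\psi_t\|^2\ge\tfrac12 .$$

By Kaplansky's theorem, $B_j$ is the strong limit of a bounded sequence of linear combinations of operators $M\otimes V(g)$ with $g\in\mathcal H_\varepsilon$. Such a sequence converges in norm after multiplication on the right by $P_n$. Lemmas 4.1(2) and 5.2 therefore give $1(H\le E+d)B_j\psi_t\to0$. Using Lemma 4.1(1), we conclude that

$$\frac d2\le\limsup_t\sum_j\langle B_j\psi_t,(H-E)B_j\psi_t\rangle\le3\kappa+2\limsup_t\langle\psi_t,d\Gamma(\omega1_{(0,\varepsilon)})\psi_t\rangle\le C\varepsilon^s .$$

This is false for small $\varepsilon$. ∎

*Proof of Theorem 3.3.* For $d>0$, the subspace $\operatorname{Ran}1(H-H^+\ge E+d)$ has the invariance required in Proposition 5.3, and $H\ge E+d$ on it. It is therefore zero, so $H=E+H^+$. By (4.2), $H$ is absolutely continuous on $\operatorname{Ran}1(N_\varepsilon^+\ge1)$. The union of these subspaces is dense in $(\ker H^+)^\perp$. ∎

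## 6. The Ising model and existence of ground states

In this section we prove the equivalence of (1), (2) and (3) in Theorem 3.2. The correlation inequalities (A1)–(A4) are stated in Appendix A.

We identify $\mathcal K$ with $L^2(\mu_0)$, where $\mu_0$ is the joint law of a uniform sign $\sigma$ and an independent white noise $q$ on $(0,\infty)$. Then $\varphi(g)=q(g)$ for real $g$, the operator $a(k)$ is the derivative $\partial_k$ with respect to $q(k)$, and $\sigma_z\psi=\psi^\flat$, where $\psi^\flat(\sigma,q)=\psi(-\sigma,q)$.

The semigroup $e^{-TH}$ is positivity improving [4, Lemma 8.1]. So $E$ is the bottom of the spectral measure of the constant function $1$. Put

$$\Psi_T=e^{-TH}1/\|e^{-TH}1\| .$$

If a normalised ground state $\Psi$ exists, it is unique up to a phase and may be taken strictly positive. In that case $\Psi_T\to\Psi$ in norm.

From now on write $v_\tau=e^{-|\tau|\omega}v$. The semigroup $e^{-\tau d\Gamma(\omega)}$ is that of an Ornstein–Uhlenbeck process. When this process starts at $q$, its $v$-component has mean $q(v_\tau)$ and covariance $W(\tau-\tau')-W(\tau+\tau')$. The Feynman–Kac formula thus reads

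$$(e^{-TH}1)(\sigma,q)=e^{\Delta T}\,\mathbb E\Big[e^{-\int_0^TX_\tau q(v_\tau)d\tau+\frac12\iint_{[0,T]^2}(W(\tau-\tau')-W(\tau+\tau'))X_\tau X_{\tau'}}\ \Big|\ X_0=\sigma\Big]. \tag{6.1}$$

Square this formula, join the two paths at time zero, and apply the Cameron–Martin formula. We find that $\Psi_T^2\mu_0$ is the law of

$$\big(X_0,\ q_0-U(X)\big),\qquad U(X)=\int_{-T}^TX_\tau v_\tau\,d\tau, \tag{6.2}$$

where $X$ has law $\langle\cdot\rangle_T$ and $q_0$ is an independent white noise.

**Lemma 6.1.** *$H$ has a ground state if and only if $\chi<\infty$.*

*Proof.* The sufficiency is essentially known [15, 3]. By (6.1), spin flip symmetry, Jensen's inequality and (A1),

$$\langle1,\Psi_T\rangle^2=\Big\langle e^{-\int_{-T}^0\int_0^TW(\tau-\tau')X_\tau X_{\tau'}}\Big\rangle_T\ge e^{-\int_0^\infty\tau W(\tau)G(\tau)d\tau}\ge e^{-\chi\|\omega^{-1/2}v\|^2}.$$

Since $\langle\Psi_T,(H-E)\Psi_T\rangle\to0$, any weak limit point of $\Psi_T$ is a ground state when $\chi<\infty$.

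Conversely, let $\Psi$ be a ground state. For $R\ge2$, let $g_R$ be the normalisation of $v1_{[1/R,2/R]}$. Put

$$\beta_R=\lim_{T\to\infty}\big\langle\langle g_R,U\rangle^2\big\rangle_T=\iint G(\tau-\tau')\langle g_R,v_\tau\rangle\langle g_R,v_{\tau'}\rangle\,d\tau d\tau'\ \ge\ cR^{-s}\int_0^RG .$$

By (A3), the fourth moment of $\langle g_R,U\rangle$ is at most three times the square of its second moment. So (6.2) and $\cos x\le1-x^2/2+x^4/24$ give

$$e^{t^2/2}\langle\Psi,V(tg_R)\Psi\rangle=\lim_{T\to\infty}\big\langle\cos(t\langle g_R,U\rangle)\big\rangle_T\le\tfrac58\qquad\text{for }t=\beta_R^{-1/2}.$$

Since $g_R\to0$ weakly, this contradicts (2.2) unless $\beta_R\to0$. Thus $\int_0^RG=o(R^s)$.

We have $\int_u^\infty W\le Cu^{-s}$ and $s<1$. Therefore the function $\Theta$ in (A4) satisfies

$$\frac1R\int_R^{2R}\Theta(L)\,dL\le CR^{-s}\int_0^{2R}G\longrightarrow0 .$$

So $\Theta(L)<1$ for some $L$, and (A4) gives $\chi<\infty$. ∎

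**Lemma 6.2.** *We have $\chi<\infty$ if and only if $\alpha<\alpha_c$. Furthermore,*

$$\frac{\Delta}{2\|\omega^{-1/2}f\|^2}\le\alpha_c^2\le\frac2{\pi^2}\int_0^{4\Delta}\frac{dk}{f(k)^2}<\infty .$$

*Proof.* Let $\chi_T=\sup_{|\tau|\le T}\int_{-T}^T\langle X_\tau X_{\tau'}\rangle_Td\tau'$. Then $\chi_T\uparrow\chi$ by (A1). Differentiation with respect to $\alpha^2$, together with (A1) and (A3), gives almost everywhere

$$0\le \frac{d\chi_T}{d(\alpha^2)}\le2\|\omega^{-1/2}f\|^2\chi_T^2 .$$

Hence $1/\chi$ is a nonincreasing function of $\alpha^2$ with Lipschitz constant $2\|\omega^{-1/2}f\|^2$. It equals $\Delta$ at $\alpha=0$. This proves the first claim and the lower bound.

Let $\alpha<\alpha_c$, and let $\rho$ be the spectral measure of $H-E$ in the vector $\sigma\Psi$. The spin-parity symmetry gives $\langle\Psi,\sigma\Psi\rangle=0$, so $\rho(\{0\})=0$. Also $\int k\,d\rho=2\Delta\langle\Psi,\sigma_z\Psi\rangle\le2\Delta$. Hence $\rho((0,4\Delta])\ge\frac12$.

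Since $a_\pm(h)\Psi=0$, the second identity in (4.1) gives

$$2\pi\|\overline\xi(H-E)\sigma\Psi\|=\|\sigma[\xi]^*\Psi\|\le2\|\xi/v\| .$$

Thus $d\rho\le(\pi v)^{-2}dk$ on $(0,\infty)$, and the upper bound follows. ∎

## 7. The ground state representation

In Sections 7 and 8 we assume $\chi<\infty$. We write $\mu=\Psi^2\mu_0$ and $r=\Psi^\flat/\Psi$. Hypothesis 1 gives

$$\int_0^\infty\|v_\tau\|^2d\tau<\infty,\qquad\|\omega^{1/2}v_\tau\|\le C\min\{\tau^{-1/2},\tau^{-1-s/2}\}. \tag{7.1}$$

In these two sections, integrals over $\tau$ and $\tau'$ run over $(0,\infty)$.

**Lemma 7.1.** *There are real measurable functions $m_\tau(\sigma,q)$ and $c_{\tau\tau'}(\sigma,q)$ such that, almost everywhere,*

$$|m_\tau|\le1,\qquad|m_\tau-m_\tau^\flat|\le2G(\tau),\qquad0\le c_{\tau\tau'}\le G(\tau-\tau'),$$

$$\partial_k\Psi=b_k\Psi,\qquad b_k:=-\int v_\tau(k)m_\tau\,d\tau,\qquad\partial_km_\tau=-\int c_{\tau\tau'}v_{\tau'}(k)\,d\tau' .$$

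*Proof.* The expectation in (6.1) is the partition function of an Ising model that is dominated in the sense of Appendix A, with $X_0$ fixed. Let $m^T$ and $c^T$ be its mean and covariance, extended by zero outside $[0,T]$. The bounds hold for these functions by (A2). The identities hold for $\Psi_T$, $m^T$ and $c^T$ by differentiation.

Take weak-$*$ limits of $m^T$ and $c^T$ in $L^\infty$ along a sequence $T\to\infty$. The bounds are preserved. The identities, tested against functions of $k$ with compact support in $(0,\infty)$, are also preserved, because $\Psi_T\to\Psi$ in norm and annihilation operators are closed. ∎

Define

$$D_k=a(k)-b_k,\qquad D(g)=\int\overline{g(k)}D_k\,dk,\qquad S\psi=(\Delta/2)^{1/2}\big(r^{1/2}\psi-r^{-1/2}\psi^\flat\big).$$

We also write $b(g)=a(g)-D(g)$. Since $|b_k|\le v(k)/k$, the map $\psi\mapsto(k^{1/2}D_k\psi)_k$ is bounded from $\mathcal Q$ to $L^2((0,\infty);\mathcal K)$.

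Let $\mathcal C$ be the algebra of bounded $F\in\mathcal Q$ for which $\int k|\partial_kF|^2dk$ is bounded. For $F\in\mathcal C$ we have $D_k(F\Psi)=\Psi\partial_kF$. The space $\mathcal C\Psi$ is dense in $\mathcal Q$. Indeed, if $\psi$ is a smooth cylinder function in $\mathcal C$, then $\psi/(\Psi+c)\in\mathcal C$ for $c>0$, and $\psi\Psi/(\Psi+c)\to\psi$ in $\mathcal Q$ as $c\downarrow0$.

Subtract the identity $\langle|F|^2\Psi,(H-E)\Psi\rangle=0$ from the energy of $F\Psi$, and polarise. This gives

$$\mathcal E(F',F):=\langle F'\Psi,(H-E)F\Psi\rangle=\int\Big(\int k\,\overline{\partial_kF'}\,\partial_kF\,dk+\frac\Delta2\,r\,\overline{(F'-F'^\flat)}\,(F-F^\flat)\Big)d\mu .$$

By density,

$$\langle\psi,(H-E)\psi\rangle=\int k\|D_k\psi\|^2dk+\|S\psi\|^2\qquad(\psi\in\mathcal Q). \tag{7.2}$$

Here $\|S\psi\|^2=\Delta\|r^{1/2}\psi\|^2-\Delta\langle\psi,\psi^\flat\rangle$, so $r^{1/2}\Lambda$ is bounded. We may therefore define bounded maps from $\mathcal Q$ to its dual by

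$$\Xi_\tau=2\int c_{\tau\tau'}D(\omega v_{\tau'})\,d\tau'-(2\Delta)^{1/2}r^{1/2}(m_\tau-m_\tau^\flat)S .$$

By Lemma 7.1,

$$\int\|\Lambda\Xi_\tau\psi\|\,d\tau\le C\int\|D(\omega v_\tau)\psi\|\,d\tau+C\|S\psi\| . \tag{7.3}$$

The next lemma replaces the pull-through formula. The usual source term $v(k)\sigma\psi$ has constant norm along the time evolution. The new source term involves only $D\psi$ and $S\psi$.

**Lemma 7.2.** *Let $\psi\in\mathcal Q$, $\operatorname{Im}z>0$ and $\psi^z=(H-z)^{-1}\psi$. For almost every $k$,*

$$D_k\psi^z=(H+k-z)^{-1}\Big(D_k\psi+\int v_\tau(k)\,\Xi_\tau\psi^z\,d\tau\Big). \tag{7.4}$$

*Proof.* Let $g$ be real and bounded, with compact support in $(0,\infty)$. By Lemma 7.1 and (7.1), $\beta=b(g)$ belongs to $\mathcal C$. For $F,F'\in\mathcal C$, the product rule gives

$$\mathcal E(F',\beta F)-\mathcal E(\beta F',F)=\mathcal E(F'\overline F,\beta)-\int\overline{F'}\Big(2\int k\,\partial_k\beta\,\partial_kF\,dk+\Delta r(\beta-\beta^\flat)(F-F^\flat)\Big)d\mu .$$

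Since $\beta\Psi=a(g)\Psi$, the usual pull-through formula gives

$$(H-E)\beta\Psi=-\big(b(\omega g)+\langle g,v\rangle\sigma\big)\Psi .$$

This evaluates the first term on the right. The second term is evaluated by Lemma 7.1. As forms on $\mathcal C\Psi$, and hence on $\mathcal Q$, we obtain

$$[H,\beta]=-b(\omega g)-\langle g,v\rangle\sigma-\int\langle g,v_\tau\rangle\,\Xi_\tau\,d\tau .$$

Subtract this from $[H,a(g)]=-a(\omega g)-\langle g,v\rangle\sigma$. The terms containing $\sigma$ cancel. As forms on $\mathcal D(H)$,

$$[H,D(g)]=-D(\omega g)+\int\langle g,v_\tau\rangle\,\Xi_\tau\,d\tau .$$

Apply this to $\psi^z$, noting that $H\psi^z\in\mathcal Q$, and let $g$ vary. ∎

For $0<\varepsilon\le1$, let $\Pi$ be the conditional expectation in $L^2(\mu)$ given the soft field $q^<=(q(g^<))_g$. We also regard $\Pi$ as an orthogonal projection on $\mathcal K$, by setting $\Pi(F\Psi)=(\Pi F)\Psi$. The following lemma is proved in Appendix B.

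**Lemma 7.3.** *If $F$ and $\int_\varepsilon^\infty|\partial_kF|^2dk$ are bounded, then almost everywhere*

$$\Pi|F-\Pi F|^2\le C\,\Pi\Big(\int_\varepsilon^\infty|\partial_kF|^2dk+r|F-F^\flat|^2\Big).$$

*The constant does not depend on $\varepsilon$.*

## 8. The soft boson bound

Put

$$\nu(\tau)=G(\tau)+\int G(\tau-\tau')\|v_{\tau'}\|\,d\tau',\qquad w(\tau)=1+\varepsilon^{-1/2}\nu(\tau).$$

The function $\nu$ is bounded. It is square integrable by (7.1) and Young's inequality. So for each $p>0$, the Cauchy–Schwarz inequality gives

$$\int w(\tau)\min\{\varepsilon,1/\tau\}^{1+p}\,d\tau\le C_p\,\varepsilon^p . \tag{8.1}$$

We measure the soft and hard parts of the gradient by

$$\|\phi\|_<=\int w(\tau)\|D(\omega v_\tau^<)\phi\|\,d\tau,\qquad\|\phi\|_>^2=\int_\varepsilon^\infty k\|D_k\phi\|^2dk+\|S\phi\|^2 .$$

By (7.1) and (7.2), both are finite and continuous on $\mathcal Q$. By (7.1) and (7.3),

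$$\int\|\Lambda\Xi_\tau\phi\|\,d\tau\le C\big(\|\phi\|_<+\|\phi\|_>\big). \tag{8.2}$$

We stress that the constants $C$ do not depend on $\varepsilon$.

**Lemma 8.1.** *There is $c_0\in(0,\frac12]$, independent of $\varepsilon$, such that for $\psi\in\mathcal Q$, $\operatorname{Im}z>0$ and $\operatorname{Re}z\le E+c_0\varepsilon$,*

$$\|\psi^z\|_>\le C\|\psi^z\|_<+C\varepsilon^{-1/2}\|\psi\| .$$

*Proof.* Let first $\phi=F\Psi$ with $F\in\mathcal C$. Put $\widetilde F=F-\Pi F$ and $\widetilde\phi=\widetilde F\Psi$. Lemma 7.3 gives

$$\|\widetilde\phi\|\le C\varepsilon^{-1/2}\|\phi\|_> . \tag{8.3}$$

By the Cauchy–Schwarz inequality, $\Pi r\le1$. Hence Lemmas 7.1 and 7.3 also give

$$\Pi|m_\tau-\Pi m_\tau|^2\le C\nu(\tau)^2 . \tag{8.4}$$

The function $\Pi F$ is the quotient of the $\mu_0$-integrals of $F\Psi^2$ and $\Psi^2$ over $\sigma$ and the hard field. Differentiating it for $k<\varepsilon$, we find

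$$\partial_k\widetilde F=(1-\Pi)\partial_kF-2\Pi\big((b_k-\Pi b_k)\widetilde F\big).$$

In particular, $\widetilde F\in\mathcal C$ and $\Pi$ is bounded on $\mathcal Q$. The hard derivatives and the spin differences of $\widetilde F$ and $F$ agree. Therefore

$$\mathcal E(\widetilde F,F)=\|\phi\|_>^2+\int_0^\varepsilon k\|(1-\Pi)D_k\phi\|^2dk+2\int\Big\langle\Psi\,\Pi\big((m_\tau-\Pi m_\tau)\widetilde F\big),\,D(\omega v_\tau^<)\phi\Big\rangle d\tau .$$

By the conditional Cauchy–Schwarz inequality, (8.4) and (8.3), the modulus of the last term is at most

$$C\|\widetilde\phi\|\int\nu(\tau)\|D(\omega v_\tau^<)\phi\|\,d\tau\le C\|\phi\|_>\|\phi\|_< .$$

Hence

$$\|\phi\|_>^2\le\operatorname{Re}\langle\widetilde\phi,(H-E)\phi\rangle+C\|\phi\|_>\|\phi\|_< .$$

This inequality and (8.3) extend to all $\phi\in\mathcal Q$ by continuity.

For $\phi=\psi^z$ we have $\langle\widetilde\phi,(H-E)\phi\rangle=\langle\widetilde\phi,\psi\rangle+(z-E)\|\widetilde\phi\|^2$. By (8.3), its real part is at most

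$$C\varepsilon^{-1/2}\|\psi\|\|\phi\|_>+Cc_0\|\phi\|_>^2 .$$

Choosing $c_0$ small finishes the proof. ∎

Let $I=[E-c_0\varepsilon,E+c_0\varepsilon]$. From now on $z=\lambda+i\gamma$ with $\lambda\in\mathbb R$ and $0<\gamma\le1$.

**Lemma 8.2.** *One can fix $\varepsilon>0$ so that the following holds. If $\psi\in\mathcal Q$ and $\int_0^\varepsilon\|D_k\psi\|^2dk<\infty$, then*

$$\sup_{0<\gamma\le1}\ \gamma\int_I\int_0^\varepsilon\|D_k\psi^{\lambda+i\gamma}\|^2\,dk\,d\lambda<\infty .$$

*Proof.* Let $\lambda\in I$. By (7.4),

$$D(\omega v_\tau^<)\psi^z=A_\tau(z)+\int M_{\tau+\tau'}(H-z)\,\Xi_{\tau'}\psi^z\,d\tau', \tag{8.5}$$

where

$$A_\tau(z)=\int_0^\varepsilon kv_\tau(k)(H+k-z)^{-1}D_k\psi\,dk,\qquad M_\theta(\zeta)=\int_0^\varepsilon\frac{p_\theta(k)}{k+\zeta}\,dk,\qquad p_\theta(k)=kv(k)^2e^{-k\theta}.$$

We first claim that for nonreal $\zeta$ with $\operatorname{Re}\zeta\ge-\varepsilon/2$,

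$$(1+|\zeta|)\,|M_\theta(\zeta)|\le C\min\{\varepsilon,1/\theta\}^{1+s}. \tag{8.6}$$

The integral $\int_0^\varepsilon p_\theta(k)k^{-1}dk$ is bounded by the right side. This proves (8.6) if $|\zeta|\ge2$ or $\operatorname{Re}\zeta\ge0$.

Otherwise put $k_0=-\operatorname{Re}\zeta$ and $J=(k_0/2,3k_0/2)\subset(0,\varepsilon)$. Outside $J$ we have $|k+\zeta|\ge k/3$, so the same bound applies. On $J$ we subtract $p_\theta(k_0)$ from the numerator. By Hypothesis 1, the integral over $J$ is then at most

$$k_0\sup_J|p_\theta'|+\pi p_\theta(k_0)\le Ck_0^{1+s}e^{-k_0\theta/4}\le C\min\{\varepsilon,1/\theta\}^{1+s}.$$

This proves (8.6). By the spectral theorem,

$$\|M_{\tau+\tau'}(H-z)\Lambda^{-1}\|\le C\min\{\varepsilon,1/\tau\}^{1+s}.$$

Now integrate the norm of (8.5) against $w$, and use (8.1), (8.2) and Lemma 8.1. We get

$$\|\psi^z\|_<\le\int w(\tau)\|A_\tau(z)\|\,d\tau+C\varepsilon^s\big(\|\psi^z\|_<+\varepsilon^{-1/2}\|\psi\|\big).$$

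Fix $\varepsilon$ so that $C\varepsilon^s\le\frac12$. Since $\|\psi^z\|_<$ is finite, its contribution on the right can be absorbed on the left.

To estimate $A_\tau$, write $(H+k-z)^{-1}=i\int_0^\infty e^{-it(H+k-z)}dt$. The unitary $e^{-itH}$ does not depend on $k$. Plancherel's theorem, used first in $\lambda$ and then in $t$, gives

$$\int_{\mathbb R}\|A_\tau(z)\|^2d\lambda\le2\pi\int_{\mathbb R}\Big\|\int_0^\varepsilon e^{-ikt}kv_\tau(k)D_k\psi\,dk\Big\|^2dt\le C\min\{\varepsilon,1/\tau\}^{2+s}\int_0^\varepsilon\|D_k\psi\|^2dk .$$

Minkowski's inequality and (8.1) with $p=s/2$ show that $\int_I\|\psi^z\|_<^2d\lambda$ is bounded uniformly in $\gamma$. By Lemma 8.1 and (8.2),

$$\sup_{0<\gamma\le1}\int_I\Big(\int\|\Lambda\Xi_\tau\psi^z\|\,d\tau\Big)^2d\lambda<\infty . \tag{8.7}$$

We return to (7.4). Its first term satisfies

$$\gamma\int_{\mathbb R}\|(H+k-z)^{-1}D_k\psi\|^2d\lambda=\pi\|D_k\psi\|^2 .$$

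For the second term, note that $v_\tau\le C$ on $(0,\varepsilon)$. The spectral theorem gives, for $\lambda\in I$ and $\phi$ in the dual of $\mathcal Q$,

$$\gamma\int_0^\varepsilon v_\tau(k)^2\|(H+k-z)^{-1}\phi\|^2dk\le C\|\Lambda\phi\|^2 .$$

Minkowski's inequality and (8.7) complete the proof. ∎

**Proposition 8.3.** *There is $\delta>0$ such that $\operatorname{Ran}1(H\le E+\delta)\subset\operatorname{Ran}1(N^+<\infty)$.*

*Proof.* Take $\varepsilon$ from Lemma 8.2 and put $\delta=c_0\varepsilon/2$. Let $u$ be a smooth function supported in $I$, with $0\le u\le1$ and $u=1$ on $[E,E+\delta]$.

Let $\psi=F\Psi$, where $F\in\mathcal C$ is a smooth cylinder function with bounded gradient. These vectors are dense in $\mathcal K$ and satisfy the assumptions of Lemma 8.2. It suffices to prove that $\phi=u(H)\psi$ satisfies $\langle\phi,N^+\phi\rangle<\infty$.

Fix $0<\varepsilon'<\varepsilon$. The map $D'=(D_k)_{\varepsilon'<k<\varepsilon}$ is bounded from $\mathcal Q$ to $L^2((\varepsilon',\varepsilon);\mathcal K)$. Since $u$ is bounded and Lipschitz, the function

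$$\lambda\mapsto\phi^z-u(\lambda)\psi^z=\big(u(H)-u(\lambda)\big)(H-z)^{-1}\psi$$

is bounded in $L^2(\mathbb R;\mathcal Q)$ uniformly in $\gamma$. Plancherel's theorem and Lemma 8.2 thus give

$$\limsup_{\gamma\downarrow0}\ 2\gamma\int_0^\infty e^{-2\gamma t}\|D'\phi_t\|^2dt=\limsup_{\gamma\downarrow0}\frac\gamma\pi\int_{\mathbb R}\|D'\phi^z\|^2d\lambda\le K,$$

where $K<\infty$ does not depend on $\varepsilon'$. In particular, $\liminf_{t\to\infty}\|D'\phi_t\|^2\le K$.

Let $h^1,\dots,h^n\in\mathfrak D$ be orthonormal and supported in $(\varepsilon',\varepsilon)$. By the Riemann–Lebesgue lemma and dominated convergence,

$$\|b(h^j_t)\|\le\int|\langle h^j_t,v_\tau\rangle|\,d\tau\longrightarrow0 .$$

So (4.1) and Bessel's inequality give

$$\sum_j\|a_+(h^j)\phi\|^2=\lim_{t\to\infty}\sum_j\|D(h^j_t)\phi_t\|^2\le K .$$

Hence $\langle\phi,(N^+_{\varepsilon'}-N^+_\varepsilon)\phi\rangle\le K$ for all $\varepsilon'$. Since $N_\varepsilon^+\le(H-E)/\varepsilon$, the claim follows as $\varepsilon'\downarrow0$. ∎

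## 9. Proof of Theorem 3.2 and Corollary 3.4

*Proof of Theorem 3.2.* Lemmas 6.1 and 6.2 show that $0<\alpha_c<\infty$ and that (1), (2) and (3) are equivalent. If (4) holds, then $H$ has an eigenvector. By Theorem 3.3 it is a ground state.

Assume (2). The subspace $\mathcal L=\operatorname{Ran}1(N^+=\infty)$ is invariant under all $e^{itH}$ and all $V_+(h)$. By Proposition 8.3, $H\ge E+\delta$ on $\mathcal L$. Proposition 5.3 then forces $\mathcal L=\{0\}$. So $\mathcal K$ is generated from $\ker H^+$ by the $V_+(h)$. By Theorem 3.3, $\ker H^+=\mathbb C\Psi$. This proves (4). ∎

*Proof of Corollary 3.4.* (1) Since $\Psi$ is annihilated by all $a_+(h)$, the map $\mathcal W_+$ is an isometry that intertwines $E+d\Gamma(\omega)$ and $H$. It is onto by Theorem 3.2.

The spin-parity operator $\sigma_z\otimes\Gamma(-1)$ fixes $\Psi$ and conjugates $V_+(h)$ into $V_+(-h)$. So $\mathcal W_+$ identifies it with $\Gamma(-1)$. The sector containing $\Psi$ is the one belonging to $F_{-|\eta|}$ [4, Theorem 3.5]. This proves the statement about the fiber operators.

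It is enough to prove the two limits for linear combinations of vectors $V_+(h)\Psi$. For these vectors,

$$e^{-itH}V_+(h)\Psi=e^{-itE}V(h_t)\Psi+o(1).$$

The operators $V(h_t)$ are bounded on $\mathcal D(N^{1/2})$ uniformly in $t$. Approximating $\Psi$ by vectors in this domain gives the first limit. The second follows from $\|[B,V(h_t)]\|\to0$ and (2.2).

(2) By Theorems 3.2 and 3.3, $\ker H^+=\{0\}$. Hence $N^+=\infty$ on all of $\mathcal K$.

Choose an orthonormal basis $h^j\in\mathfrak D$ of $\mathcal H$ that is a union of bases of the spaces $L^2((2^l,2^{l+1}))$, $l\in\mathbb Z$. The projection

$$1\Big(\sum_{j\le m}a^\dagger(h_t^j)a(h_t^j)\le n\Big)$$

dominates $1(N\le n)$. It is the integral of the Weyl operators $V(h_t)$, with $h$ in the span of $h^1,\dots,h^m$, against a fixed integrable function. Hence

$$\limsup_{t\to\infty}\|1(N\le n)\psi_t\|\le\Big\|1\Big(\sum_{j\le m}a_+^\dagger(h^j)a_+(h^j)\le n\Big)\psi\Big\| .$$

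As $m\to\infty$, the right side tends to $\|1(N^+\le n)\psi\|=0$. ∎

## Appendix A. Correlation inequalities

Let $J$ be a compact interval containing $0$. Consider the law of $X$ weighted by

$$\exp\Big(\frac12\iint_{J^2}K(\tau,\tau')X_\tau X_{\tau'}+\int_Jh(\tau)X_\tau\Big),$$

where $h\in L^1(J)$ is real and $K$ is continuous and symmetric. We call this model **dominated** if $0\le K(\tau,\tau')\le W(\tau-\tau')$.

Replacing $X$ by its step approximation on a grid gives a finite ferromagnetic Ising model. Its expectations converge by dominated convergence as the mesh tends to zero (compare [24, 3]). The following inequalities for finite ferromagnets therefore carry over.

**(A1)** (Griffiths.) For $h=0$, the two point function is nonnegative and increases with $K$ and $J$. In particular, $G$ exists, and $\langle X_\tau X_{\tau'}\rangle\le G(\tau-\tau')$ in every dominated model with $h=0$.

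**(A2)** (FKG, and Ding–Song–Sun [9, Theorem 1.1 and Corollary 1.3].) In a finite ferromagnet with an arbitrary external field, possibly infinite at some sites, the covariance of two spins is nonnegative and at most their correlation in zero field. Also, the influence of fixing one spin on the mean of another is largest in zero field. Thus, if $\langle\cdot\rangle^\pm$ is a dominated model conditioned on $X_0=\pm1$, then

$$0\le\langle X_\tau X_{\tau'}\rangle^\pm-\langle X_\tau\rangle^\pm\langle X_{\tau'}\rangle^\pm\le G(\tau-\tau'),\qquad0\le\langle X_\tau\rangle^+-\langle X_\tau\rangle^-\le2G(\tau).$$

The two conditioned laws can be coupled so that $X^+\ge X^-$.

**(A3)** (Lebowitz [18].) For $h=0$, the four point function is at most the sum, over the three pairings, of the products of two point functions.

**(A4)** (Simon [21], in the form given by the proof of [10, Lemma 2.7].) In a finite ferromagnet with couplings $J_{yy'}$ and no field, let $A$ be a set of sites with $x\in A$ and $x'\notin A$. Then

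$$\langle X_xX_{x'}\rangle\le\sum_{y\in A,\ y'\notin A}\langle X_xX_y\rangle\tanh(J_{yy'})\langle X_{y'}X_{x'}\rangle .$$

Take $A=[x-L,x+L]$. Use $\tanh J\le1$ on the two nearest neighbour bonds leaving $A$, and $\tanh J\le J$ on the others. Passing to the continuum and integrating over $x'$ gives

$$\chi_T\le2L+\Theta(L)\chi_T,\qquad\Theta(L)=2G(L)+\iint_{|y|<L<|y'|}G(y)W(y-y')\,dy\,dy',$$

with $\chi_T$ as in the proof of Lemma 6.2. So $\Theta(L)<1$ implies $\chi<\infty$.

## Appendix B. Proof of Lemma 7.3

The use of [9] to prove functional inequalities up to the critical point is due to Bauerschmidt and Dagallier [2]. We combine it with the Brownian transport argument of Mikulincer and Shenfeld [20].

It is enough to prove the inequality with $\Psi_T$ in place of $\Psi$, uniformly in $T$. Indeed, the integrated inequality passes to the limit, because $\Psi_T\to\Psi$ in norm and the functions involved are bounded. The pointwise inequality is then recovered by multiplying $F$ by indicator functions of $q^<$.

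We use the representation (6.2) and condition on $q^<$ throughout. Let $\pi_\pm$ be the conditional probabilities of $\sigma=\pm1$, and let $\mu_\pm$ be the corresponding conditional laws of the hard field. Put $F_\pm=F(\pm1,\cdot)$.

*Step 1: the inequality for fixed spin.* Let $p$ be the orthogonal projection onto the span of finitely many functions $v1_{J_j}$, where the $J_j$ are disjoint bounded intervals in $(\varepsilon,\infty)$. The functions $e^{-k|\tau|}$ decrease in $k$. So Chebyshev's integral inequality on each $J_j$ gives

$$0\le\langle pv_\tau,pv_{\tau'}\rangle\le\langle v_\tau^>,v_{\tau'}^>\rangle .$$

Let $B_t$ be a standard Brownian motion in the real range of $p$, independent of $X$ and $q^<$. Put $Z_t=B_t-t\,pU(X)$ for $0\le t\le1$. Then $Z_1$ has the conditional law of $pq$.

By Bayes' formula, the law of $X$ given $q^<$ and the path of $Z$ up to time $t$ is an Ising model. Its field is $-q(v_\tau^<)-\langle Z_t,v_\tau\rangle$, and its kernel is

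$$W(\tau-\tau')-\langle v_\tau^<,v_{\tau'}^<\rangle-t\langle pv_\tau,pv_{\tau'}\rangle\ \ge\ W(\tau-\tau')-W(|\tau|+|\tau'|)\ \ge\ 0 .$$

So it is dominated. Condition also on $X_0=\pm1$. By (A2) and Young's inequality, the conditional variance of $\langle g,U\rangle$, for a real unit vector $g$, is at most

$$\iint G(\tau-\tau')|\langle g,v_\tau\rangle||\langle g,v_{\tau'}\rangle|\,d\tau d\tau'\le\chi\int_{\mathbb R}\|v_\tau\|^2d\tau=\chi\|\omega^{-1/2}v\|^2=:L .$$

In its own filtration, $Z$ solves $dZ_t=d\widetilde B_t+\beta_t(Z_t)dt$. Here $\widetilde B$ is a Brownian motion, and $-\beta_t(y)$ is the conditional mean of $pU$ given $Z_t=y$. The Jacobian of $\beta_t$ is the conditional covariance of $pU$, so $\beta_t$ is $L$-Lipschitz.

By Gronwall's lemma, $Z_1$ is an $e^L$-Lipschitz function of $\widetilde B$ with respect to the Cameron–Martin norm. The Gaussian Poincaré inequality on Wiener space now gives

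$$\operatorname{Var}_{\mu_\pm}(F_\pm)\le e^{2L}\int\!\!\int_\varepsilon^\infty|\partial_kF_\pm|^2dk\,d\mu_\pm \tag{B.1}$$

when $F$ depends on the hard field only through $pq$.

For general $F$, let $p$ increase to $1_{(\varepsilon,\infty)}$, and approximate $F$ by its conditional expectations under $\mu_0$ given $(\sigma,q^<,pq)$. These and their hard gradients converge boundedly almost everywhere. So (B.1) holds in general.

*Step 2: comparison of the two spin values.* The coupling in (A2) satisfies

$$\mathbb E\|U(X^+)-U(X^-)\|\le2\chi\|v\| .$$

So this distance is at most $4\chi\|v\|$ with probability at least $\frac12$. Two translates of white noise whose means are within this distance have a common part of mass bounded below. By (6.2), the measure $\mu_+\wedge\mu_-$ therefore has mass at least some $\theta>0$ that depends only on $\chi\|v\|$.

Let $M_\pm$ be the mean of $F_\pm$ under $\mu_\pm$. Integrating the triangle inequality against $\mu_+\wedge\mu_-$ gives

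$$\frac\theta3|M_+-M_-|^2\le\operatorname{Var}_{\mu_+}(F_+)+\operatorname{Var}_{\mu_-}(F_-)+\int|F_+-F_-|^2\,d(\mu_+\wedge\mu_-). \tag{B.2}$$

We also have

$$\pi_+\pi_-\int|F_+-F_-|^2\,d(\mu_+\wedge\mu_-)\le\int|F_+-F_-|^2\sqrt{\pi_+\pi_-\,d\mu_+\,d\mu_-}=\frac12\,\Pi\big(r|F-F^\flat|^2\big). \tag{B.3}$$

Finally,

$$\Pi|F-\Pi F|^2=\sum_\pm\pi_\pm\operatorname{Var}_{\mu_\pm}(F_\pm)+\pi_+\pi_-|M_+-M_-|^2 .$$

Inserting (B.2), (B.3) and (B.1) proves the lemma. ∎
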